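# Small-time global exact controllability of the hard-sphere Boltzmann equation from large velocities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boltzmann equation for hard spheres on the three-dimensional torus, with a source acting only on the particles whose speed exceeds an arbitrarily large threshold. We prove that every smooth nonnegative state can be driven exactly, in any positive time, to any local Maxwellian and to any positive state close to one. The control and the solution are smooth, and the solution stays nonnegative. We also prove local exact controllability along every positive trajectory. The linearised equation is not controllable, and the global result fails whenever the set of uncontrolled velocities is unbounded. The proof combines collisions between oscillating beams, the inversion of a spherical mean transform, a Nash iteration and an excursion through high densities.

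## 1. Introduction

The Boltzmann equation governs the distribution $f(t,x,v)$ of a dilute gas whose particles move freely between binary collisions. This article asks whether the whole gas can be steered exactly when one can only add or remove fast particles. The slow particles must then be reached through collisions.

For $T>0$ and an open set of velocities $\mathcal O\subset\mathbb R^3$, we consider
$$
\partial_t f+v\cdot\nabla_x f=Q(f,f)+1_{\mathcal O}(v)\,G,\qquad (t,x,v)\in[0,T]\times\mathbb T^3\times\mathbb R^3, \tag{1.1}
$$
where $G$ is the control. The hard-sphere collision operator is $Q(f,g)=Q^+(f,g)-f\,\nu(g)$, with
$$
Q^+(f,g)(v)=\frac1{4\pi}\int_{\mathbb R^3}\!\int_{\mathbb S^2}|v-v_*|\,f(v')g(v_*')\,d\sigma\,dv_*,\qquad
\nu(g)(v)=\int_{\mathbb R^3}|v-v_*|\,g(v_*)\,dv_*,
$$
$$
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
$$

### 1.1. Main results

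#### 1.1.1. Smooth trajectories

Let $\mathscr S$ be the space of smooth functions on $\mathbb T^3\times\mathbb R^3$ whose derivatives all decay rapidly in $v$. With $\langle v\rangle=(1+|v|^2)^{1/2}$ and $B_r=\{|v|<r\}$, set
$$
\|f\|_s=\max_{|\alpha|\le s}\ \sup_{x,v}\ \langle v\rangle^5|\partial_{x,v}^\alpha f|,\qquad |f|_{s,r}=\|f\|_{C^s(\mathbb T^3\times\overline{B_r})}.
$$
The proofs also use the operators $\mathcal T_\varepsilon=\partial_t+\varepsilon v\cdot\nabla_x$, for $0\le\varepsilon\le1$.

**DEFINITION 1.1.** Let $R\ge1$. An *$(\varepsilon,R)$-trajectory* on an interval $I$ is a nonnegative function $f\in C^\infty(I;\mathscr S)$ such that $\mathcal T_\varepsilon f=Q(f,f)$ for $|v|\le R$.

If $\mathbb R^3\setminus\mathcal O\subset B_R$, a $(1,R)$-trajectory solves (1.1) with the control $G=\mathcal T_1f-Q(f,f)$. This control belongs to $C^\infty(I;\mathscr S)$ and is supported in $\{|v|\ge R\}$.

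A *local Maxwellian* is a function
$$
\mathcal M(x,v)=\varrho(x)\,(2\pi\theta(x))^{-3/2}\exp\Big(-\frac{|v-u(x)|^2}{2\theta(x)}\Big),
$$
where $\varrho>0$, $\theta>0$ and $u$ are smooth. It satisfies $Q(\mathcal M,\mathcal M)=0$. We write $M$ for the equilibrium with $\varrho=\theta=1$ and $u=0$.

#### 1.1.2. The controllability problem

Given $f_0$, $f_1$ and $T$, we look for a control and a nonnegative solution of (1.1) with $f(0)=f_0$ and $f(T)=f_1$. Our main result imposes no smallness on $f_0$ and no lower bound on $T$.

**THEOREM 1.2.** *Let $\mathcal O$ have bounded complement and let $\mathcal M$ be a local Maxwellian. There exists $\delta>0$ with the following property. For every $T>0$, every nonnegative $f_0\in\mathscr S$ and every positive $f_1\in\mathscr S$ with $\|f_1-\mathcal M\|_{46}\le\delta$, there exist a control $G\in C^\infty([0,T];\mathscr S)$ supported in $\{v\in\mathcal O\}$ and a nonnegative solution $f\in C^\infty([0,T];\mathscr S)$ of (1.1) such that*
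$$
f(0)=f_0,\qquad f(T)=f_1 .
$$

The second result holds along any positive trajectory, however far from equilibrium.

**THEOREM 1.3.** *Let $\bar f$ be a positive $(1,R)$-trajectory on $[0,T]$. There exists $\delta>0$ such that, if $f_0,f_1\in\mathscr S$ are nonnegative and*
$$
|f_0-\bar f(0)|_{46,2R}\le\delta,\qquad |f_1-\bar f(T)|_{46,2R}\le\delta,
$$
*then some $(1,R)$-trajectory on $[0,T]$ joins $f_0$ to $f_1$.*

**REMARK 1.4.** By Theorem 1.2 and Proposition 1.6 below, every nonnegative state of $\mathscr S$ can be driven to $M$ from $\mathcal O$ if and only if $\mathbb R^3\setminus\mathcal O$ is bounded. We have not tried to lower the index $46$.

### 1.2. Previous work

#### 1.2.1. The controllability of kinetic equations

The nonlinear theory has mostly concerned collisionless models. Glass [12] treated the Vlasov–Poisson system and identified slow particles as an obstruction. Glass and Han-Kwan added external forces [13] and studied the relativistic Vlasov–Maxwell system [14]. In these works the control is localised in space, and a self-consistent field accelerates the slow particles. Equation (1.1) has no such field.

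For collisional models, the exact controllability results that we know concern linear equations. The closest to our setting is that of Beauchard and Zuazua [6], who proved null controllability of the Kolmogorov equation from the complement of a bounded set of velocities. Thick and moving control sets are studied in [2, 5], and negative results are given in [15]. The positive results rely on hypoelliptic smoothing, which the hard-sphere equation lacks. Bal and Jollivet [3] studied boundary control of stationary linear Boltzmann equations, with speeds bounded away from zero.

For the nonlinear, spatially homogeneous Boltzmann equation, Basile, Benedetto, Bertini and Heydecker [4] joined distributions of finite energy and entropy by paths of finite large-deviation cost. Their control modifies the collision rates themselves and is not localised. To our knowledge, exact controllability to an equilibrium by a source localised in phase space was open for the Boltzmann equation, even for small data and large times.

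#### 1.2.2. A short review on the Boltzmann equation

We refer to [21] for a survey. The gain operator $Q^+$ is a generalised Radon transform and has a regularising effect, as shown by Lions [16] and Wennberg [22]. For control purposes this means that derivatives are lost when it is inverted. We use the homogeneous theory of Carleman [7] and of Mouhot and Villani [18], recalled in Appendix A. No global regularity result for the inhomogeneous equation is needed.

#### 1.2.3. Obstructions to controllability

There are two obstructions, both proved in Section 7. The first concerns small velocities and rules out a proof by linearisation at equilibrium.

**PROPOSITION 1.5.** *Let $R>0$. There exists $g_0\in C_c^\infty(B_R)$, independent of $x$, such that for no $T>0$ is there a function $g\in C^1([0,T];\mathscr S)$ with*
$$
\mathcal T_1g=Q(M,g)+Q(g,M)\ \text{ for }|v|<R,\qquad g(0)=g_0,\qquad g(T)=0 .
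$$

The second concerns large velocities.

**PROPOSITION 1.6.** *Assume that $\mathbb R^3\setminus\mathcal O$ is unbounded, and let $f_0=M+\eta e^{-\langle v\rangle}$ with $\eta>0$. No nonnegative solution $f\in C^1([0,T];\mathscr S)$ of (1.1) joins $f_0$ to a local Maxwellian.*

#### 1.2.4. The return method and oscillating controls

Coron's return method [8] gains controllability by leaving a state and coming back to it. Here the fast part of the distribution makes many short excursions of this kind. Their linear effect on the slow particles averages out, while their quadratic effect persists.

The use of second-order terms to reach missing directions appears in Coron and Crépeau [9]. The extraction of such terms by fast oscillations appears in Agrachev and Sarychev [1]. The device of prescribing a force and then realising it as a velocity integral of a distribution placed in the control region is used by Moyano [19, Section 3]. We need a quadratic version of it, which rests on an inversion formula of Finch, Patch and Rakesh [11]. The loss of derivatives is handled by smoothing, as in Nash [20], on a summable sequence of time intervals (see [17] for time-iteration methods). Passing along a path of equilibria is also a known device; see [10].

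#### 1.2.5. Strategy of the proof of Theorem 1.2

**Step 1.** We show that any smooth function, of either sign, agrees on a ball of velocities with a sum $\sum_jQ(w_j,w_j)$, where the $w_j$ are supported far from that ball.

**Step 2.** We make the $w_j$ oscillate in time at distinct frequencies. This cancels a small perturbation up to a much smaller error. Iterating gives Theorem 1.3.

**Step 3.** We raise the density until transport is negligible, and follow a reference trajectory of the equation without transport. A very fast beam then removes the excess mass. This brings the gas arbitrarily close to the desired state in an arbitrarily short time, and Step 2 finishes the proof.

#### 1.2.6. Outline of the paper

Section 2 collects estimates on $Q$ and solves a truncated Cauchy problem. Section 3 constructs the beams, Section 4 proves Theorem 1.3, and Section 5 constructs the reference trajectory. Theorem 1.2 is proved in Section 6 and the two obstructions in Section 7. Section 8 contains some comments.

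#### 1.2.7. Notation and functional framework

We fix $R\ge1$ and two cut-offs $\chi,\chi_1\in C_c^\infty(B_{2R};[0,1])$, with $\chi=1$ on $B_R$ and $\chi_1=1$ on $\operatorname{supp}\chi$. We also fix $\vartheta\in C^\infty(\mathbb R;[0,1])$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

A property holds "on $B_r$" if it holds for all $x\in\mathbb T^3$ and $v\in B_r$. For functions supported in a fixed ball of velocities, $\|\cdot\|_s$ is equivalent to the $C^s$ norm. Constants may depend on $R$.

## 2. Some remarks on the collision operator

The operator $Q^+$ is symmetric. By translation invariance, $Q^+$ and $Q$ obey the Leibniz rule for derivatives in $t$, $x$ and $v$. Conservation of energy gives $\langle v'\rangle\langle v_*'\rangle\ge\max(\langle v\rangle,\langle v_*\rangle)$. Hence both operators map $\mathscr S\times\mathscr S$ continuously into $\mathscr S$, and interpolation gives
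$$
\|\chi Q(f,g)\|_s\le C_s\sum_{i+j\le s}\|f\|_i\|g\|_j\le C_s\big(\|f\|_0\|g\|_s+\|f\|_s\|g\|_0\big). \tag{2.1}
$$
The velocity $v$ lies on the sphere with diameter $[v',v_*']$. Consequently,
$$
\operatorname{supp}_vf,\ \operatorname{supp}_vg\subset B(a,r)\quad\Longrightarrow\quad \operatorname{supp}_vQ^+(f,g)\subset B(a,2r). \tag{2.2}
$$
We also use Carleman's representation [7, 21]:
$$
Q^+(f,g)(v)=\frac1\pi\int_{\mathbb R^3}\frac{g(\xi)}{|v-\xi|}\Big(\int_{\Pi_{v,\xi}}f\,dS\Big)d\xi , \tag{2.3}
$$
where $\Pi_{v,\xi}$ is the plane through $v$ orthogonal to $\xi-v$.

On bounded time intervals, and for functions supported in a fixed ball of velocities, integration along characteristics gives
$$
\|g(t)\|_s\le C_s\|g(t_0)\|_s+C_s\Big|\int_{t_0}^t\|\mathcal T_\varepsilon g(t')\|_s\,dt'\Big| , \tag{2.4}
$$
uniformly in $\varepsilon$. Our trajectories will be built from the truncated equation
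$$
\mathcal T_\varepsilon g=\chi Q(g+\Phi,g+\Phi)-\lambda g+\Psi,\qquad g(t_0)=g_0 . \tag{2.5}
$$

**LEMMA 2.1.** *Let $r\ge2R$ and $\Phi\in C^\infty(I;\mathscr S)$. Let $\lambda$, $\Psi$ and $g_0$ be smooth, with $\Psi$ and $g_0$ vanishing for $|v|\ge r$.*

(i) *Near $t_0$, equation (2.5) has a unique smooth solution vanishing for $|v|\ge r$. It extends in $I$, in both time directions, as long as $\|g\|_0$ stays bounded.*

(ii) *If $g_0,\Phi,\Psi\ge0$ and $\chi\Phi=0$, then $g\ge0$ for $t\ge t_0$.*

*Proof.* By (2.1) and (2.4), the Duhamel formulation is a contraction in each $C^s$ for short times. The right-hand side of (2.1) is linear in the highest norm, so Gronwall's lemma bounds $\|g\|_s$ as long as $\|g\|_0$ is bounded. Time derivatives are recovered from the equation. This proves (i).

Under the assumptions of (ii), the solution is, locally in time, the limit of the scheme
$$
\mathcal T_\varepsilon g^{n+1}+\big(\lambda+\chi\nu(g^n+\Phi)\big)g^{n+1}=\chi Q^+(g^n+\Phi,g^n+\Phi)+\Psi,\qquad g^{n+1}(t_0)=g_0,
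$$
started from $0$. This scheme preserves nonnegativity. ∎

**COROLLARY 2.2.** *Let $q\in\mathscr S$ be nonnegative, and positive on $\overline{B_{2R}}$. There is an $(\varepsilon,R)$-trajectory, defined in a neighbourhood of $t_0$, with $f(t_0)=q$. It is positive if $q$ is.*

*Proof.* Take $f=g+(1-\chi_1)q$, where $\mathcal T_\varepsilon g=\chi Q(f,f)$ and $g(t_0)=\chi_1q$. On $\operatorname{supp}\chi$, the function $f$ is positive for short times by continuity. Elsewhere it equals $\chi_1(v)\,q(x-\varepsilon(t-t_0)v,v)+(1-\chi_1(v))\,q(x,v)$. ∎

## 3. Construction of the colliding beams

The goal of this section is to produce an arbitrary source at small velocities by collisions between fast particles.

**PROPOSITION 3.1.** *Let $\mu\ge1$ and $E\ge0$. Let $h$ be smooth, vanish for $|v|\ge3R$, and satisfy $\|h\|_s\le\Lambda_s\mu^sE$ for all $s\ge0$. There exist smooth real functions $w_j(x,v)$, $j\ge1$, supported in $\{7R\le|v|\le26R\}$, such that*
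$$
\sum_{j\ge1}Q(w_j,w_j)=h\quad\text{on }B_{2R}, \tag{3.1}
$$
$$
\sum_{j\ge1}j^l\|w_j\|_s\le C_{s,l}\,\mu^{s+9l+10}E^{1/2}\qquad(s,l\ge0). \tag{3.2}
$$
*The constants $C_{s,l}$ depend only on $s$, $l$, $R$ and the sequence $(\Lambda_s)$.*

### 3.1. Inversion of the spherical means

The following formula is due to Finch, Patch and Rakesh [11]. We include a short proof.

**LEMMA 3.2.** *Let $h\in C_c^\infty(B_\rho)$ and $H(p,r)=\int_{\mathbb S^2}h(p+r\sigma)\,d\sigma$. For $|v|<\rho$,*
$$
h(v)=-\frac1{8\pi^2\rho}\int_{|p|=\rho}\Big[\frac1r\,\partial_r^2\big(r^2H\big)\Big](p,|v-p|)\,dS(p). \tag{3.3}
$$

*Proof.* Let $(\delta_k)$ be a nonnegative approximate identity on $\mathbb R$. We integrate
$$
\delta_k\big(|v-p|^2-|\xi-p|^2\big)\,h(\xi)
$$
over $\xi\in B_\rho$ and $|p|=\rho$. As $k\to\infty$, the integral in $\xi$ tends to $\frac r2H(p,r)$, where $r=|v-p|$.

On the other hand, $|v-p|^2-|\xi-p|^2=2(v-\xi)\cdot\big(\frac{v+\xi}2-p\big)$. The projection of the area measure of the sphere onto a diameter has constant density $2\pi\rho$. The integral of $\delta_k$ in $p$ is therefore at most $\pi\rho/|v-\xi|$, and it tends to this value because $|v+\xi|<2\rho$. By dominated convergence,
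$$
\int_{|p|=\rho}\Big[\frac r2H\Big](p,|v-p|)\,dS(p)=\pi\rho\int\frac{h(\xi)}{|v-\xi|}\,d\xi .
$$
We now apply $\Delta_v$. On the left it acts as $r^{-1}\partial_r^2(r\,\cdot)$, and on the right it gives $-4\pi^2\rho\,h(v)$. ∎

### 3.2. Proof of Proposition 3.1

*Step 1. A two-particle kernel.* Choose $\psi_1\in C_c^\infty((10R,11R))$ with integral $1$. Applying Lemma 3.2 for each $x$ and averaging over $\rho$, we get
$$
h(x,v)=\int_{\mathbb R^3}F(x,p,|v-p|)\,dp\quad\text{on }B_{2R},\qquad
F=-\frac{\psi_1(|p|)}{8\pi^2|p|}\,\frac1r\,\partial_r^2(r^2H).
$$
On the support of $F$ we have $10R\le|p|\le11R$ and $7R\le r\le14R$.

Choose $\psi_2\in C_c^\infty((-1/2,1/2))$ with $\int_{\mathbb S^2}\psi_2(\sigma_1)\,d\sigma=1$. Write a pair of velocities as $(\xi,\xi_*)=(p+r\sigma,p-r\sigma)$ and set
$$
W(x,\xi,\xi_*)=\frac{\pi}{4r}\,\psi_2\Big(\frac{p\cdot\sigma}{|p|}\Big)F(x,p,r).
$$
This function is smooth, and $\|W\|_{C^s}\le C_s\|h\|_{s+2}$. On its support,
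$$
|p\pm r\sigma|^2\ge|p|^2+r^2-r|p|\ge\tfrac34|p|^2 ,
$$
so both $\xi$ and $\xi_*$ lie in the shell $\Sigma=\{8R\le|v|\le25R\}$. The substitution $v_*=2p-v$, for which $dv_*=8\,dp$ and $|v-v_*|=2r$, gives
$$
\frac1{4\pi}\iint|v-v_*|\,W(x,v',v_*')\,d\sigma\,dv_*=\int F(x,p,|v-p|)\,dp=h(x,v)\quad\text{on }B_{2R}. \tag{3.4}
$$

*Step 2. Separation of variables.* Cover $\Sigma$ by finitely many open balls $D_i$ of radius $R$ centred in $\Sigma$. Choose $\zeta_i\in C_c^\infty(D_i)$ with $\sum_i\zeta_i^2=1$ on $\Sigma$.

For each pair $(i,i')$, expand $\zeta_i(\xi)\zeta_{i'}(\xi_*)W$ in products of sines and cosines of the nine variables $(x,\xi,\xi_*)$, using the period $60R$ in the velocities. Multiply the result by $\zeta_i(\xi)\zeta_{i'}(\xi_*)$, sum over $(i,i')$, and order the terms by increasing frequency. The $j$-th term has frequency comparable to $j^{1/9}$, and we obtain
$$
W=\sum_{j\ge1}c_j\,a_j(x,\xi)\,b_j(\xi_*),\qquad \|a_j\|_s+\|b_j\|_s\le C_sj^{s/9},\qquad |c_j|\le C_sj^{-s/9}\|h\|_{s+2}.
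$$
Each $a_j$ and each $b_j$ is supported, in velocity, in one of the balls $D_i$. By (2.2) and (3.4), we have on $B_{2R}$
$$
Q^+(a_j,a_j)=Q^+(b_j,b_j)=0,\qquad\sum_jc_jQ^+(a_j,b_j)=h .
$$

*Step 3. Conclusion.* Put
$$
w_j=(|c_j|/2)^{1/2}\big(a_j+\operatorname{sgn}(c_j)\,b_j\big).
$$
Since $w_j$ vanishes on $B_{2R}$, so does its loss term. Thus $Q(w_j,w_j)=c_jQ^+(a_j,b_j)$ there, which proves (3.1).

The hypothesis on $h$ gives $|c_j|\le C_N\mu^2E\,(1+j/\mu^9)^{-N}$ for every $N$. Hence
$$
\sum_jj^{\,l+s/9}|c_j|^{1/2}\le C_{s,l}\,\mu E^{1/2}\,(\mu^9)^{l+s/9+1},
$$
which proves (3.2). ∎

## 4. Iteration argument

We prove a form of Theorem 1.3 that allows trajectories to be glued smoothly in time.

**PROPOSITION 4.1.** *Let $\bar f$ be a positive $(\varepsilon,R)$-trajectory on $[0,T]$. There exists $\delta>0$ with the following property. Let $f^0$ and $f^1$ be $(\varepsilon,R)$-trajectories, defined on $[0,\eta_0]$ and $[T-\eta_0,T]$ for some $\eta_0>0$, such that*
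$$
|f^0(0)-\bar f(0)|_{46,2R}\le\delta,\qquad|f^1(T)-\bar f(T)|_{46,2R}\le\delta .
$$
*Then there is an $(\varepsilon,R)$-trajectory on $[0,T]$ which equals $f^0$ near $t=0$ and $f^1$ near $t=T$.*

Theorem 1.3 follows from this proposition and Corollary 2.2, since $f_0$ and $f_1$ are positive on $\overline{B_{2R}}$ when $\delta$ is small. In this section, constants may depend on $\bar f$ and $T$.

### 4.1. The perturbed equation

Set
$$
L(t)u=\chi\big[Q(\bar f(t),u)+Q(u,\bar f(t))\big],\qquad\Gamma(u,u')=\tfrac12\chi\big[Q(u,u')+Q(u',u)\big].
$$
We look for $f=\bar f+g+w$, where $w$ vanishes on $B_R$ and
$$
\mathcal T_\varepsilon g=L(g+w)+\Gamma(g+w,g+w)+(1-\chi)\Psi . \tag{4.1}
$$
This equation is of the form (2.5). For any $w$ and $\Psi$ of this kind, it implies $\mathcal T_\varepsilon f=Q(f,f)$ on $B_R$.

Let $U(t,t')$ be the propagator of $\mathcal T_\varepsilon-L$ on functions vanishing for $|v|\ge3R$. By (2.1) and (2.4), it is bounded for each norm $\|\cdot\|_s$. Moreover,
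$$
\partial_{t'}U(t,t')u=U(t,t')\big(\varepsilon v\cdot\nabla_x-L(t')\big)u,\qquad\|U(t,t')u-u\|_s\le C_s|t-t'|\,\|u\|_{s+1}. \tag{4.2}
$$

### 4.2. One step of the iteration

**LEMMA 4.2.** *Let $\mu$ be large enough, $\tau=\mu^{-22}$ and $[t_0,t_0+\tau]\subset[0,T]$. Let $h$ be smooth and vanish for $|v|\ge r$, where $2R\le r\le3R-1/\mu$. Assume that*
$$
E:=\|h\|_0\le\mu^{-44}.
$$
*There exist smooth functions $w$ and $\Psi$, compactly supported in $(t_0,t_0+\tau)$, with $w$ supported in $\{7R\le|v|\le26R\}$, such that the solution of (4.1) with $g(t_0)=h$ exists on $[t_0,t_0+\tau]$. Both $\Psi$ and $g$ vanish for $|v|\ge r+1/\mu$. For all $s,l\ge0$,*
$$
\|\partial_t^lw\|_s+\|\partial_t^l\Psi\|_s\le C_{s,l}\,\mu^{s+32l+21}E^{1/2},\qquad\|g\|_s\le C_s\big(\|h\|_s+\mu^{s-1}E^{1/2}\big), \tag{4.3}
$$
*and $h'=g(t_0+\tau)$ satisfies*
$$
\|h'\|_0\le C_s\big(\mu^{-s}\|h\|_s+\mu^{-1}E+\mu^{-s}\big),\qquad\|h'\|_s\le C_s\big(\|h\|_s+\mu^{s-1}E+1\big). \tag{4.4}
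$$
*The constants do not depend on $\mu$, $h$, $r$ or $t_0$.*

*Proof.* *Step 1. Smoothing.* Let $\varphi$ be a real Schwartz function on $\mathbb R^6$ whose Fourier transform equals $1$ near the origin, and let $\varphi_\mu=\mu^6\varphi(\mu\,\cdot)$. Let $\zeta(v)$ equal $1$ on $B_r$, vanish outside $B_{r+1/\mu}$, and satisfy $|\partial^\alpha\zeta|\le C_\alpha\mu^{|\alpha|}$. Set
$$
h^\sharp=\zeta\,(\varphi_\mu*h),\qquad h^\flat=h-h^\sharp=\zeta\,(h-\varphi_\mu*h).
$$
Since $\|h-\varphi_\mu*h\|_{C^i}\le C_s\mu^{i-s}\|h\|_s$ for $i\le s$, we have
$$
\|h^\sharp\|_s\le C_s\mu^sE,\qquad\|h^\flat\|_0\le C_s\mu^{-s}\|h\|_s,\qquad\|h^\flat\|_s\le C_s\|h\|_s . \tag{4.5}
$$

*Step 2. The control.* Let $(w_j)$ be given by Proposition 3.1 applied to $-h^\sharp$, so that $\sum_j\Gamma(w_j,w_j)=-\chi h^\sharp$. Fix a real $\beta\in C_c^\infty((0,1))$ with $\int\beta^2=1$. With $y=(t-t_0)/\tau$, define
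$$
w=\sqrt{2/\tau}\;\beta(y)\sum_{j\ge1}\cos(2\pi j\mu y)\,w_j,\qquad\Psi=-\tau^{-1}\beta(y)^2\,h^\sharp .
$$
The first estimate in (4.3) follows from (3.2) and (4.5). Put $A=\mu^{21}E^{1/2}$. Then
$$
\|w\|_s\le C_s\mu^sA,\qquad A\le\mu^{-1},\qquad E\le\tau A=\mu^{-1}E^{1/2}. \tag{4.6}
$$
As long as $\|g\|_0\le1$, estimates (2.1) and (2.4) and Gronwall's lemma give
$$
\|g\|_s\le C_s\big(\|h\|_s+\mu^s\tau A\big). \tag{4.7}
$$
In particular $\|g\|_0\le C\tau A<1$ for large $\mu$. The solution therefore exists on the whole interval, and (4.3) holds.

*Step 3. The final state.* Let $t_1=t_0+\tau$ and $J=\Gamma(w,w)+(1-\chi)\Psi$. Duhamel's formula gives $h'=U(t_1,t_0)h+I_1+I_2+I_3$, where
$$
I_1=\int_{t_0}^{t_1}U(t_1,t)Lw\,dt,\qquad I_2=\int_{t_0}^{t_1}U(t_1,t)J\,dt,
$$
$$
I_3=\int_{t_0}^{t_1}U(t_1,t)\big[2\Gamma(g,w)+\Gamma(g,g)\big]dt .
$$

**First term.** Let $Z_j(y)=U(t_1,t_0+\tau y)L(t_0+\tau y)w_j$. By (4.2) and (3.2),
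$$
\sum_j\sup_y\|\partial_y^lZ_j\|_s\le C_{s,l}\,\tau^l\sum_j\|w_j\|_{s+l}\le C_{s,l}\,\mu^{s+10}.
$$
We have
$$
I_1=\sqrt{2\tau}\,\sum_j\int_0^1\cos(2\pi j\mu y)\,\beta(y)Z_j(y)\,dy .
$$
Each integration by parts gains a factor $\mu^{-1}$, with no boundary term. Hence $\|I_1\|_s\le C_{s,N}\mu^{-N}$ for every $N$.

**Second term.** Integration by parts also gives, uniformly in $j,j'\ge1$,
$$
2\int_0^1\beta^2\cos(2\pi j\mu y)\cos(2\pi j'\mu y)\,dy=\delta_{jj'}+O(\mu^{-N}).
$$
Using (2.1) and (3.2) to sum the errors, we obtain, in every norm $\|\cdot\|_s$ and for every $N$,
$$
\int_{t_0}^{t_1}J\,dt=\sum_j\Gamma(w_j,w_j)-(1-\chi)h^\sharp+O(\mu^{-N})=-h^\sharp+O(\mu^{-N}).
$$
Moreover, $\|J\|_{s+1}\le C_s\mu^{s+43}E$ by (4.5) and (4.6). By (4.2), replacing $U$ by the identity in $I_2$ costs at most $C_s\tau^2\mu^{s+43}E=C_s\mu^{s-1}E$. Thus
$$
\|I_2+h^\sharp\|_s\le C_{s,N}\big(\mu^{s-1}E+\mu^{-N}\big).
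$$

**Third term.** By (2.1), (4.6) and (4.7),
$$
\|I_3\|_s\le C_s\big(\tau A\|h\|_s+\mu^s\tau^2A^2\big)\le C_s\big(\mu^{-1}\|h\|_s+\mu^{s-2}E\big).
$$

**Conclusion.** By (4.2) and (4.5), $\|U(t_1,t_0)h^\sharp-h^\sharp\|_s\le C_s\mu^{s-21}E$. The two terms $\pm h^\sharp$ cancel, and
$$
\|h'-U(t_1,t_0)h^\flat\|_s\le C_{s,N}\big(\mu^{-1}\|h\|_s+\mu^{s-1}E+\mu^{-N}\big).
$$
Together with (4.5), this gives (4.4). ∎

### 4.3. Proof of Proposition 4.1

*Step 1. The recurrence.* Let $\mu_n=n!$. Start at a time $t_{n_0}\in(0,T/8)$ from a smooth function $h_{n_0}$ vanishing for $|v|\ge2R$. For $n\ge n_0$, apply Lemma 4.2 with $\mu=\mu_n$ on $[t_n,t_{n+1}]$, where $t_{n+1}=t_n+\mu_n^{-22}$, and call the final state $h_{n+1}$. The supports stay in $B_{3R}$, since $\sum_{n\ge2}1/n!<1\le R$.

We must check that the smallness hypothesis of the lemma persists. For $s\ge1$, set
$$
Y_n^{(s)}=\mu_n^{s-1}\big(\mu_n^{-s}\|h_n\|_s+\mu_n^{-1/2}\|h_n\|_0\big).
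$$
Whenever the $n$-th step can be carried out, (4.4) and $\mu_{n+1}=(n+1)\mu_n$ give
$$
Y^{(s)}_{n+1}\le C_s\Big(\frac1{n+1}+\frac{(n+1)^{s-1}}{\mu_n^{1/2}}\Big)Y_n^{(s)}+C_s\frac{(n+1)^{s-1}}{\mu_n}.
$$
There is therefore an index $n(s)$ such that
$$
Y^{(s)}_{n+1}\le\tfrac12Y_n^{(s)}+\tfrac12\qquad\text{for }n\ge n(s). \tag{4.8}
$$
Take $n_0\ge n(46)$ so large that Lemma 4.2 applies for $\mu\ge\mu_{n_0}$ and $\sum_{n\ge n_0}\mu_n^{-22}<T/8$. There is $\delta_1>0$, depending only on $n_0$, such that $\|h_{n_0}\|_{46}\le\delta_1$ implies $Y^{(46)}_{n_0}\le1$. The bound $Y_n^{(46)}\le1$ gives $\|h_n\|_0\le\mu_n^{-44}$. By induction, all the steps can be carried out and $Y_n^{(46)}\le1$ for all $n\ge n_0$.

By (4.3), $|g|+|w|\le C/\mu_{n_0}$, and both functions vanish for $|v|>26R$. We choose $n_0$ large enough, in terms of the minimum of $\bar f$ on $\{|v|\le26R\}$, that $f=\bar f+g+w$ is positive.

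*Step 2. Convergence.* By (4.8), the sequence $(Y_n^{(s)})_n$ is bounded for every $s$. Thus $\|h_n\|_0=O(\mu_n^{-N})$ for every $N$, and $\|h_n\|_s=O(\mu_n)$ for every $s$. By interpolation, $\|h_n\|_s\to0$ for every $s$.

Let $T_*=\lim t_n<T/4$. The functions $w$ and $\Psi$ vanish near each $t_n$, so $g$ is a smooth solution of (4.1) on $[t_{n_0},T_*)$. By (4.3), all derivatives of $w$ and $\Psi$, and all $(x,v)$-derivatives of $g$, tend uniformly to zero as $t\to T_*$. By (4.1), so do the derivatives of $g$ involving time. Setting $f=\bar f$ for $t\ge T_*$ therefore gives a smooth trajectory.

*Step 3. Starting from $f^0$.* Let $u=f^0-\bar f$ and
$$
\Psi_0=\mathcal T_\varepsilon(\chi_1u)-\chi\big[Q(f^0,f^0)-Q(\bar f,\bar f)\big].
$$
This function vanishes for $|v|\le R$ and for $|v|\ge2R$. For small $\eta>0$, define $f$ on $[0,\eta]$ by
$$
f=\bar f+g+\vartheta(t/\eta)(1-\chi_1)u,
$$
$$
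\mathcal T_\varepsilon g=\chi\big[Q(f,f)-Q(\bar f,\bar f)\big]+\vartheta(t/\eta)\Psi_0,\qquad g(0)=\chi_1u(0).
$$
Then $\mathcal T_\varepsilon f=Q(f,f)$ on $B_R$. By uniqueness, $g=\chi_1u$ and $f=f^0$ on $[0,\eta/2]$.

The coefficients of this equation are bounded in each norm $\|\cdot\|_s$, uniformly in $\eta$. For $\eta$ small, the solution thus exists on $[0,\eta]$ and satisfies $\|g\|_{46}\le C\delta$, with $C$ independent of $f^0$. If $\delta$ is small, $f$ is positive on $\overline{B_{2R}}$. For $|v|\ge2R$, it is a convex combination of $\bar f$ and $f^0$.

For $t\ge\eta$, the equation for $g$ reduces to (4.1) with $w=\Psi=0$. Choosing $\delta$ with $C\delta\le\delta_1$, we continue smoothly by Steps 1 and 2, with $t_{n_0}=\eta$. We obtain a trajectory equal to $f^0$ near $0$ and to $\bar f$ for $t\ge T/4$.

*Step 4. Arriving at $f^1$.* Reversing time replaces $(\varepsilon,Q)$ by $(-\varepsilon,-Q)$. No estimate in this section depends on these signs: Lemma 2.1(ii) was not used, and Proposition 3.1 applies to $h^\sharp$ as well as to $-h^\sharp$. The same construction therefore gives a trajectory equal to $\bar f$ for $t\le3T/4$ and to $f^1$ near $T$. We join the two at $T/2$. ∎

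## 5. Construction of a reference trajectory

In this section we prove approximate controllability for large data.

**PROPOSITION 5.1.** *For every local Maxwellian $\mathcal M$ there exists $\delta>0$ with the following property. Let $f_0\in\mathscr S$ be nonnegative, let $q\in\mathscr S$ be positive with $\|q-\mathcal M\|_{46}\le2\delta$, and let $T',\delta'>0$. There exist $t_1\in(0,T')$ and a $(1,R)$-trajectory $f$ on $[0,t_1]$ such that*
$$
f(0)=f_0,\qquad\|f(t_1)-q\|_{46}<\delta'.
$$

### 5.1. The equation without transport

**LEMMA 5.2.** *For every local Maxwellian $\mathcal M$ there exists $\delta>0$ with the following property. For every positive $q\in\mathscr S$ with $\|q-\mathcal M\|_{46}\le2\delta$, there is a $(0,2R)$-trajectory $P$ on some interval $[0,S]$ with $P(0)=0$ on $B_{2R}$ and $P(S)=q$.*

*Proof.* Every local Maxwellian $\mathcal N$ is a positive stationary $(0,2R)$-trajectory. Let $\delta(\mathcal N)$ be given by Proposition 4.1 for this trajectory on $[0,1]$, with $2R$ in place of $R$. Set
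$$
\mathcal U(\mathcal N)=\{u\in\mathscr S:\ |u-\mathcal N|_{46,4R}<\delta(\mathcal N)\}.
$$

Choose a nonzero, nonnegative $p_0\in C_c^\infty(\mathbb R^3\setminus\overline{B_{2R}})$. By Theorem A.1, the homogeneous solution issued from $p_0$ converges in $\mathscr S$ to a Maxwellian $M_*$. Once it has entered $\mathcal U(M_*)$, Proposition 4.1 connects it to the stationary trajectory $M_*$.

Linear interpolation of the parameters $(\varrho,u,\theta)$ gives a continuous path of local Maxwellians from $M_*$ to $\mathcal M$. By compactness, we can subdivide this path so that any two consecutive points lie in a common set $\mathcal U(\mathcal N)$. Proposition 4.1 connects the corresponding stationary trajectories.

Finally, take $2\delta<\delta(\mathcal M)$. Proposition 4.1 connects $\mathcal M$ to the trajectory through $q$ given by Corollary 2.2. Each connecting piece agrees with its neighbours near its endpoints, so the concatenation is smooth. ∎

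### 5.2. Removal of mass by a fast beam

**LEMMA 5.3.** *Let $\tilde f$ be a $(1,R)$-trajectory on $[0,t_1]$, with $\tilde f(t_1)>0$ on $\overline{B_{2R}}$. Let $m_1\in(0,1)$ and $\delta'>0$. There is a $(1,R)$-trajectory $f$ on $[0,t_1]$ such that*
$$
f(0)=\tilde f(0),\qquad\|f(t_1)-m_1\tilde f(t_1)\|_{46}<\delta' .
$$

*Proof.* Fix a nonnegative $b_0\in C_c^\infty(B_1)$ with integral $1$. For large $V$, set $b(v)=V^{-1}b_0(v-Ve_1)$. On $B_{2R}$ we have $b=0$, and $Q^+(b,b)=0$ by (2.2). Also, $\nu(b)=1+O(V^{-1})$ in $C^{46}(\overline{B_{2R}})$. By (2.3) and the Leibniz rule, $\|\chi Q^+(u,b)\|_{46}\le CV^{-2}\|u\|_{46}$. Consequently,
$$
\big\|\chi\big[2Q^+(u,b)+(1-\nu(b))u\big]\big\|_{46}\le CV^{-1}\|u\|_{46}. \tag{5.1}
$$

For small $\eta>0$, choose a nonnegative $\kappa\in C_c^\infty((t_1-\eta,t_1))$ with integral $\log(1/m_1)$, and let $m(t)=\exp(-\int_0^t\kappa)$. Define
$$
f=m\tilde f+\kappa b+g,\qquad\mathcal T_1g=\chi\big[Q(f,f)-mQ(\tilde f,\tilde f)+\kappa m\tilde f\big],\qquad g(0)=0 .
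$$
Then $g=0$ on $[0,t_1-\eta]$. Since $m'=-\kappa m$, we have $\mathcal T_1f=Q(f,f)$ on $B_R$. With $u=m\tilde f+g$, the equation for $g$ reads
$$
\mathcal T_1g=\chi\big[Q(u,u)-mQ(\tilde f,\tilde f)\big]+\kappa\chi\big[2Q^+(u,b)+(1-\nu(b))u-g\big].
$$
As long as $\|g\|_{46}\le1$, estimates (2.1), (2.4) and (5.1) give
$$
\|g(t)\|_{46}\le C\int_{t_1-\eta}^t\big(1+\kappa V^{-1}+\kappa\|g\|_{46}\big)\,dt' .
$$
By Gronwall's lemma, $\|g\|_{46}\le C(\eta+V^{-1})$, where $C$ depends on $\tilde f$ and $m_1$ but not on $\eta$ or $V$.

For $\eta$ small and $V$ large, $g$ therefore exists up to $t_1$ and is as small as we wish. It is supported in $\operatorname{supp}\chi$, where $m\tilde f$ has a positive lower bound for times near $t_1$. Hence $f\ge0$. Finally, $f(t_1)=m_1\tilde f(t_1)+g(t_1)$. ∎

### 5.3. Proof of Proposition 5.1

Let $\delta$, $P$ and $S$ be given by Lemma 5.2, and set
$$
\lambda=(1-\chi)\nu(P),\qquad\Psi=(\chi_1-\chi)Q^+(P,P)\ge0 .
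$$
Both functions vanish on $B_R$. Since $\partial_tP=Q(P,P)$ on $B_{2R}$ and $\chi\chi_1=\chi$, we have
$$
\partial_t(\chi_1P)=\chi Q(P,P)-\lambda\chi_1P+\Psi,\qquad\chi_1P(0)=0 . \tag{5.2}
$$

*Step 1. Restoring a small transport term.* For small $\varepsilon>0$, let
$$
\Phi=(1-\chi_1)\big[\vartheta(t/\varepsilon)\,\varepsilon f_0+(1-\vartheta(t/\varepsilon))P\big].
$$
Let $g$ solve (2.5) with these $\Phi$, $\lambda$, $\Psi$ and with $g(0)=\varepsilon\chi_1f_0$. By Lemma 2.1(ii), $F=g+\Phi$ is nonnegative. It is thus an $(\varepsilon,R)$-trajectory with $F(0)=\varepsilon f_0$.

By (5.2), the difference $d=g-\chi_1P$ satisfies
$$
\mathcal T_\varepsilon d=\chi\big[Q(F,F)-Q(P,P)\big]-\lambda d-\varepsilon v\cdot\nabla_x(\chi_1P),\qquad d(0)=\varepsilon\chi_1f_0 .
$$
Here $F-P=d+\big(\Phi-(1-\chi_1)P\big)$. The last bracket is bounded for $\|\cdot\|_{46}$, uniformly in $\varepsilon$, and vanishes for $t\ge\varepsilon$. Gronwall's lemma gives $\|d\|_{46}\le C\varepsilon$ as long as $\|d\|_{46}\le1$. For $\varepsilon$ small, $F$ therefore exists on $[0,S]$, and
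$$
\|F(S)-q\|_{46}\le C\varepsilon .
$$

*Step 2. Scaling and conclusion.* The function $\tilde f(t)=\varepsilon^{-1}F(t/\varepsilon)$ is a $(1,R)$-trajectory on $[0,\varepsilon S]$, with $\tilde f(0)=f_0$. Fix $\varepsilon$ so small that $\varepsilon S<T'$, $C\varepsilon<\delta'/2$ and $F(S)>0$ on $\overline{B_{2R}}$. Since $\varepsilon\tilde f(\varepsilon S)=F(S)$, Lemma 5.3 with $t_1=\varepsilon S$, $m_1=\varepsilon$ and accuracy $\delta'/2$ gives the required trajectory. ∎

## 6. Proof of Theorem 1.2

Choose $R\ge1$ with $\mathbb R^3\setminus\mathcal O\subset B_R$, and let $\delta$ be given by Proposition 5.1 for $\mathcal M$. All trajectories in this section are $(1,R)$-trajectories.

By Corollary 2.2, there exist $\eta\in(0,T/4)$ and a positive trajectory $\bar f$ on $[T-\eta,T]$ such that $\bar f(T)=f_1$ and $q=\bar f(T-\eta)$ satisfies $\|q-\mathcal M\|_{46}\le2\delta$. Let $\delta'$ be given by Proposition 4.1 for $\bar f$. Let $\delta_M$ be given by the same proposition for the stationary trajectory $M$ on an interval of length $T/8$.

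*Step 1. From $f_0$ to equilibrium.* Proposition 5.1, applied with target $M$, gives a trajectory issued from $f_0$, of duration less than $T/8$, which ends at distance less than $\delta_M$ from $M$. We follow it until slightly before its final time, when this inequality already holds. Proposition 4.1 then connects it to the stationary trajectory $M$ in time $T/8$.

*Step 2. From equilibrium to a neighbourhood of $q$.* Proposition 5.1 also gives a trajectory $f^\circ$ issued from $M$, of duration less than $T/8$, which ends at distance less than $\delta'$ from $q$. Choose two interior times $t'<t''$ of its interval such that
$$
\|f^\circ(t')-M\|_{46}<\delta_M,\qquad\|f^\circ(t'')-q\|_{46}<\delta' .
$$
Proposition 4.1 connects the stationary trajectory $M$ to $f^\circ$, reached at its time $t'$, in time $T/8$. We then follow $f^\circ$ until its time $t''$.

*Step 3. From a neighbourhood of $q$ to $f_1$.* We apply Proposition 4.1 to $\bar f$, with $f^0$ a time translate of $f^\circ(t''+\cdot)$ and $f^1=\bar f$. This reaches $f_1$ in time $\eta$.

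*Conclusion.* The three steps last less than $3T/4$ in total. Between Steps 1 and 2, we remain at $M$ for the rest of the available time. The result is a trajectory $f$ on $[0,T]$ joining $f_0$ to $f_1$, and $G=\mathcal T_1f-Q(f,f)$ is the required control. ∎

## 7. Proof of the obstructions

*Proof of Proposition 1.5.* After averaging in $x$, we may assume that $g$ does not depend on $x$. By (2.3), the equation on $B_R$ is $\partial_tg+\nu(M)g=Kg$, where
$$
Ku(v)=\int k(v,z)\,u(v+z)\,dz,\qquad k(v,z)=\frac{c}{|z|}\exp\Big(-\frac{(v\cdot z)^2}{2|z|^2}\Big)-M(v)|z|
$$
for some constant $c>0$. For $v\in B_R$ and $z\neq0$,
$$
|\partial_v^\alpha\partial_z^\beta k|\le C_{\alpha,\beta}\big(|z|^{-1-|\beta|}+|z|\big).
$$

Let $r<r'\le R$. Split $k$ smoothly into a part supported in $\{|z|<r'-r\}$ and a part vanishing near $z=0$. For the second part, all derivatives of $Ku$ can be moved onto the kernel. For the first part, one derivative can, since $|z|^{-2}$ is locally integrable. Thus
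$$
\|Ku\|_{C^{s+1}(B_r)}\le C_{s,r,r'}\big(\|u\|_{C^s(B_{r'})}+\|u\|_0\big).
$$
If $g(T)=0$, then on $B_R$
$$
g(t)=-\int_t^Te^{(t'-t)\nu(M)}Kg(t')\,dt' .
$$
An induction over nested balls gives constants $\Lambda_s>0$, depending only on $s$ and $R$, such that
$$
|\partial_{v_1}^sg_0(0)|\le\Lambda_s\sup_{t\in[0,T]}\|g(t)\|_0\qquad\text{whenever }s\ge T .
$$
By Borel's lemma, there is $g_0\in C_c^\infty(B_R)$ with $\partial_{v_1}^sg_0(0)=s\Lambda_s$ for all $s$. For this datum we would get $s\le\sup_t\|g(t)\|_0$ for all $s\ge T$, which is impossible. ∎

*Proof of Proposition 1.6.* There is a constant $C$, depending on $f$, such that $\nu(f)\le C\langle v\rangle$. For $v\notin\mathcal O$, the nonnegativity of the gain term gives
$$
f(T,x+Tv,v)\ge e^{-CT\langle v\rangle}f_0(x,v)\ge\eta\,e^{-(CT+1)\langle v\rangle}.
$$
This is incompatible with Gaussian decay along an unbounded sequence in $\mathbb R^3\setminus\mathcal O$. ∎

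## 8. Perspectives and comments

Our control is localised in velocity but acts at every position. We do not prove exact controllability by a source localised in space or by boundary inflow. In those settings the beams must solve the transport equation, so they cannot be modulated in time independently at each point. Proposition 3.1 does not depend on how the beams are generated and may be useful there.

Theorem 1.2 allows any nonnegative initial state in $\mathscr S$, but its targets lie near local Maxwellians. We do not know the full set of reachable states. Nor do we estimate the cost of the global control, which passes through very high densities.

The isotropy of hard-sphere scattering is what reduces (3.4) to unweighted spherical means. A general angular kernel would require inverting a weighted transform, which we have not done here.

## Appendix A. Review of the spatially homogeneous Boltzmann equation

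The following statement combines the classical theory of Carleman [7] with the uniform regularity and convergence results of Mouhot and Villani [18].

**THEOREM A.1.** *Let $p_0$ be a nonzero, nonnegative Schwartz function on $\mathbb R^3$. The hard-sphere equation $\partial_tp=Q(p,p)$, $p(0)=p_0$, has a global nonnegative solution conserving mass, momentum and energy. For all $s,k\ge0$,*
$$
\sup_{t\ge0}\|\langle v\rangle^kp(t)\|_{H^s(\mathbb R^3)}<\infty .
$$
*As $t\to\infty$, $p(t)$ converges in $L^1(\mathbb R^3)$ to the Maxwellian with the same mass, momentum and energy as $p_0$.*

By interpolation, the convergence holds in the Schwartz topology. Since $Q$ is continuous on $\mathscr S\times\mathscr S$, the equation also gives $p\in C^\infty([0,\infty);\mathscr S)$.
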